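\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,amscd,mathrsfs,enumitem}
\usepackage[left=3cm,top=3.5cm,right=3cm]{geometry}
\setlist[enumerate]{label=\textnormal{(\arabic*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\CC}{\mathsf C}
\newcommand{\fX}{\mathscr X}
\newcommand{\cO}{\mathscr O}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\der}{\mathrm{der}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\MT}{MT}
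\DeclareMathOperator{\KS}{KS}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Generators for Hodge classes and cycles at a tropical limit]{Generators for Hodge classes on abelian varieties and existence of cycles to all orders at a tropical limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kontsevich proposed to test the Hodge conjecture by specializing abelian varieties to tropical limits. We study which classes this test can reach, and the outcome of a sharpened form of it. We prove that the Hodge classes on all complex abelian varieties are generated by divisors, split Weil classes, and two explicit series of classes of codimension two. The Weil classes and one of these series live on totally degenerate families, and they suffice when the Mumford--Tate group has no compact factor. We then prove that on any totally degenerate family over a number field, every monodromy invariant class of even degree comes from vector bundles on each infinitesimal neighborhood of the degenerate fiber.
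\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of the main theorems}

\subsection{Generators for Hodge classes on abelian varieties}
Our first result describes the Hodge classes of an arbitrary abelian variety.

\begin{thm}[Generators for Hodge classes]\label{thm:gen}
Under linear combinations, cup products, and pull-backs and push-forwards by homomorphisms, the Hodge classes on complex abelian varieties are generated by divisor classes and by the following three series:
\begin{itemize}
\item[(W)] Weil classes on abelian varieties of split Weil type;
\item[(S)] spin classes, of codimension two, on powers of Kuga--Satake varieties;
\item[(T)] tensor classes, of codimension two.
\end{itemize}
If $A$ has no compact factor, the Hodge classes on $A$ are generated by divisor classes and the series \textnormal{(W)} and \textnormal{(S)} alone.
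\end{thm}

The three series are defined in Section~\ref{sec:series}. We say that $A$ has \emph{no compact factor} if the adjoint group of its Mumford--Tate group has no compact simple factor over $\R$. Totally degenerate families, which appear in the next statement, are defined in Section~\ref{sec:intro2}.

\begin{cor}\label{cor:main}
\leavevmode
\begin{enumerate}
\item The Hodge conjecture holds for all abelian varieties if and only if it holds for split Weil classes and for the classes of codimension two on abelian varieties.
\item If the Hodge conjecture fails for an abelian variety with no compact factor, then it fails for a Weil class or a spin class on the very general member of a totally degenerate family of abelian varieties.
\end{enumerate}
\end{cor}

For abelian varieties of CM type, Andr\'e~\cite{And92}, building on Deligne~\cite{Del82}, showed that split Weil classes generate all Hodge classes, and Hazama~\cite{Haz03} reduced the Hodge conjecture to codimension two. The conjecture in the CM case is the subject of the recent preprint~\cite{OAI26}, which we do not use. Markman~\cite{Mar25} proved that the Weil classes of imaginary quadratic fields are algebraic on fourfolds and on split sixfolds. Beyond the CM case there are exceptional classes of another nature, such as those arising from Mumford's fourfolds~\cite{Mum69}. Deligne's method reaches them by deforming to a CM point, an operation which is not known to preserve algebraicity. Every operation in Theorem~\ref{thm:gen} does preserve it.

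Part (2) of the corollary concerns a proposal of Kontsevich, explained by Zharkov~\cite{Zha20}. An algebraic cycle on a degenerating abelian variety specializes to a tropical cycle, so a tropical obstruction would refute the Hodge conjecture. With this motivation, Amini and Piquerez~\cite{AP20} proved the tropical Hodge conjecture for rationally triangulable smooth projective tropical varieties. The test requires a maximal degeneration, and Brosnan~\cite{Bro26} pointed out that this restricts the families of Weil type to which it applies. By the corollary, any counterexample with no compact factor can be moved to a family with such a degeneration.

\subsection{The Hodge conjecture to all orders}\label{sec:intro2}
A subvariety of the generic fiber of a degeneration leaves behind more than a tropical cycle. Its closure cuts out a flat subscheme on every infinitesimal neighborhood of the special fiber. This gives a sharper test, and it makes sense for all varieties.

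Let $k\subset\C$ be a number field, and let $f\colon X\to S$ be a surjective morphism of smooth projective geometrically connected $k$-varieties. We call $f$ \emph{totally degenerate} at $s\in S(k)$ if the rational motive of the fiber $Y=f^{-1}(s)$ is mixed Tate. This holds when $Y$ is stratified by split tori, or by complements of hyperplane arrangements. Examples are the semistable models of families with a smooth tropical limit~\cite{IKMZ}, and the families carrying the classes (W) and (S), see Proposition~\ref{prop:td}. Let $Y_n\subset X$ be defined by the $n$-th power of the ideal of $Y$.

\begin{thm}[Hodge conjecture to all orders]\label{thm:formal}
Assume that $f$ is totally degenerate at $s$. Let $p\geq1$, and let $\alpha\in H^{2p}(X_u,\Q)$ be a monodromy invariant class on a smooth complex fiber. Let $\tilde\alpha\in H^{2p}(X(\C),\Q)$ be an extension of $\alpha$. Then the following hold.
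\begin{enumerate}
\item The class $\alpha$ is motivated in the sense of Andr\'e. In particular, it is a Hodge class.
\item There are an integer $m\geq1$ and an element $(\xi_n)\in\varprojlim_n K_0(Y_n)$ such that $\ch(\xi_1)=m\,\tilde\alpha|_Y$ in $H^{\bullet}(Y(\C),\Q)$.
\item Let $\fX$ be a connected Cohen--Macaulay scheme, flat and projective over $\C[[t]]$, with a morphism to $X_\C$ sending its special fiber into $Y$. Put $\fX_n=\fX\otimes\C[t]/(t^n)$, and let $\eta$ be an ample class. For every $n$, there is a closed subscheme of $\fX_n$ of codimension $p$, flat over $\C[t]/(t^n)$, whose special fiber has homology class
\[\bigl((p-1)!\,m\,\tilde\alpha+c_n\,\eta^p\bigr)\cap[\fX_1]\qquad\text{for some }c_n\in\Z.\]
\end{enumerate}
\end{thm}

The extension $\tilde\alpha$ exists by the global invariant cycle theorem~\cite[4.1.1]{Del71}. In (3), one can take for $\fX$ a regular model, mapping to $X_\C$, of the fiber of $f$ over a formal arc through $s$. The theorem applies in particular to split Weil classes in every dimension and for every CM field.

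Bloch--Esnault--Kerz~\cite{BEK14} and Morrow~\cite{Mor14} gave criteria for a given $K$-theory class on a smooth fiber to lift to all orders. Binda--Lundemo--Merici--Park~\cite{BLMP26} treated semistable fibers. Our lifting step uses the same trace methods. The new point is that no class on the special fiber is assumed to exist: it is produced from the cohomology class.

Neither theorem proves the Hodge conjecture. We do not show that any of the three series is algebraic. In Theorem~\ref{thm:formal}, the integers $c_n$ may grow with $n$, and we do not show that the formal class comes from the generic fiber. What the theorem excludes is an obstruction to algebraicity visible on a thickening of finite order.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} fixes notation and defines the three series. Section~\ref{sec:models} studies the representations which occur in the first cohomology of abelian varieties, and Section~\ref{sec:proofgen} proves Theorem~\ref{thm:gen}. Section~\ref{sec:tate} constructs $K$-theory classes on mixed Tate varieties, and Section~\ref{sec:proofformal} lifts them to prove Theorem~\ref{thm:formal}. Corollary~\ref{cor:main} is proved in Section~\ref{sec:proofcor}.

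\section{Preliminaries on Hodge classes}\label{sec:prelim}

Abelian varieties are taken up to isogeny. We write $H^i(A)=H^i(A,\Q)$, and omit Tate twists when they play no role.

\subsection{The Mumford--Tate group}
Let $G$ be the inverse limit of the Mumford--Tate groups $\MT(A)$ of all complex abelian varieties. It is a connected pro-reductive group over $\Q$. Its representations are the polarizable Hodge structures in the Tannakian category generated by the $H^1(A)$. The Hodge cocharacter $\mu$ acts with weight $p$ in type $(p,q)$.

The Lie algebra $\g$ of $G^\der_\C$ is a product of simple Lie algebras. All its representations below are finite dimensional and factor through finitely many simple factors. Let $\nu\in\g$ be the component in $\g$ of the derivative of $\mu$. We have $\bar\nu=-\nu$, and the eigenvalues of $\operatorname{ad}\nu$ lie in $\{-1,0,1\}$. The \emph{level} of an irreducible representation of $\g$ or $G_\C$ is the difference between the largest and the smallest eigenvalue of $\nu$. Levels add under tensor products of representations of disjoint sets of factors.

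The group $\Aut(\C)$ permutes the simple factors of $\g$, and acts on representations by $W\mapsto\tau W$. We call the results \emph{conjugates}. A simple factor comes from a compact real factor exactly when the component of $\nu$ in it vanishes, and we then call it \emph{compact}. By the minimality of Mumford--Tate groups, every simple factor has a non-compact conjugate.

Let $E\subset\C$ be a CM field, and let $n\colon\Hom(E,\C)\to\Z$ be a function such that $n(\sigma)+n(\bar\sigma)$ is a constant $w$. Give the $\sigma$-eigenline of $E\otimes\C$ the type $(n(\sigma),n(\bar\sigma))$. This is a Hodge structure of weight $w$. The eigenline of the inclusion $E\subset\C$ is a character $\chi$ of $G_\C$, and $\mu$ has weight $n(\tau|_E)$ on $\tau\chi$. Every character arises in this way. We call $\chi$ a \emph{CM type} if $w=1$ and $n$ takes values in $\{0,1\}$. These are the characters occurring in the $H^1$ of CM abelian varieties.

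If a totally real or CM field $E$ acts on a polarizable Hodge structure, there is a polarization whose adjunction induces complex conjugation on $E$. To see this, average a polarization over the compact group $\{z\in E\otimes\R\mid z\bar z=1\}$, and approximate by a rational form with the same equivariance properties. We always choose such polarizations.

\subsection{The three series}\label{sec:series}

\subsubsection*{Weil classes}
Let a CM field $E$ act on $A$, with $\dim_EH^1(A)=2N$. A polarization can be written $\operatorname{Tr}_{E/\Q}(\delta\phi)$, where $\bar\delta=-\delta$ and $\phi$ is Hermitian. We say that $A$ is of \emph{split Weil type} if, for some polarization, $\phi$ has a totally isotropic subspace of dimension $N$. By Landherr's theorem, this means that $\phi$ has signature $(N,N)$ at every place and discriminant $(-1)^N$, see~\cite[\S4]{Del82}. The \emph{Weil classes} are the elements of $\bigwedge^{2N}_EH^1(A)\subset H^{2N}(A)$.

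\subsubsection*{Spin classes}
Let $F$ be a totally real field. Let $T$ be a quadratic space over $F$ of odd dimension at least five, with an $F$-linear Hodge structure of weight zero polarized by the trace of the quadratic form. We require that, for \emph{every} $\sigma\colon F\to\R$, the space $T_\sigma=T\otimes_{F,\sigma}\R$ has only the types $(1,-1)$, $(0,0)$ and $(-1,1)$, with $h^{1,-1}=1$. We call $T$ a \emph{K3 space} over $F$.

Let $\mathcal G\subset\operatorname{Res}_{F/\Q}\operatorname{GSpin}(T)$ be the subgroup where the spinor norm lies in $\mathbb G_m$. The Kuga--Satake construction~\cite{KS67,Del72}, applied at each $\sigma$, lifts the Hodge structure to $\mathcal G_\R$. Left multiplication then makes the full Clifford algebra $C(T)$, viewed as a $\Q$-vector space, into the $H^1$ of an abelian variety $\KS(T)$. The group $G$ acts on $C(T)$ through $\mathcal G$, and the induced action on $T$ is the given one.

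The Lie algebra $\so(T_\sigma)\subset C^+(T_\sigma)$ acts by left multiplication. Its Casimir element gives a $\mathcal G$-invariant tensor
\[\Omega_\sigma=\sum_a x_a\otimes x^a\ \in\ \End\bigl(C(T_\sigma)\bigr)^{\otimes2},\]
where $(x_a)$ and $(x^a)$ are dual bases for the Killing form. For $c\in F$, the tensor $\sum_\sigma\sigma(c)\Omega_\sigma$ is rational. A polarization identifies it with a Hodge class in $H^4(\KS(T)^4)$. These are the \emph{spin classes}.

\subsubsection*{Tensor classes}
Let a CM field $E$ act on $A_1,\dots,A_4$, with $\dim_EH^1(A_4)=1$. Suppose given an $E$-linear isomorphism of Hodge structures
\[H^1(A_1)\otimes_EH^1(A_2)\ \xrightarrow{\ \sim\ }\ H^1(A_3)\otimes_EH^1(A_4).\]
Both sides are direct summands of the tensor products over $\Q$. Using polarizations, the isomorphism therefore defines a Hodge class in $H^4(A_1\times\dots\times A_4)$. These are the \emph{tensor classes}. The case where $A_2$ is also of CM type is close to the half twists of van Geemen~\cite{vG01}.

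\subsection{The group attached to a system of classes}
By a \emph{system} we mean a graded $\Q$-algebra $\CC(A)$ of Hodge classes for each abelian variety $A$, such that these algebras contain the divisor classes and are stable under pull-backs and push-forwards by homomorphisms.

\begin{lemma}\label{lem:Pi}
For each system $\CC$, there is an affine group scheme $\Pi\supset G$, acting on $\Q(1)$ and on the cohomology of all abelian varieties compatibly with products and homomorphisms, such that
\[\CC(A)\cap H^{2p}(A)=H^{2p}(A)(p)^{\Pi}.\]
\end{lemma}

\begin{proof}
The classes of $\CC$ on products compose as correspondences. By~\cite[\S5]{Mil99}, graphs of homomorphisms, K\"unneth projectors, and the operators of Lefschetz theory lie in the algebra generated by divisors. The Hodge--Riemann relations thus give a positive involution on each algebra of self-correspondences of degree zero. As in~\cite[\S6]{DM82}, the resulting category of motives is semisimple Tannakian. Take for $\Pi$ the automorphism group of its Betti fiber functor.
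\end{proof}

\section{Representations occurring in the first cohomology}\label{sec:models}

\subsection{Models}
An irreducible representation $R$ of $\g$ is \emph{admissible} if all its conjugates have level at most one. A \emph{model} of $R$ is an irreducible representation $W$ of $G_\C$ which restricts to $R$ and occurs in $H^1(A,\C)$ for some $A$. By Riemann's theorem, an irreducible representation of $G_\C$ of weight one is a model exactly when the weights of $\mu$ on all its conjugates lie in $\{0,1\}$. In particular, a representation with a model is admissible.

\begin{lemma}\label{lem:field}
Let $W$ be a model. For every sufficiently large CM field $E\subset\C$, there is an abelian variety $A$ with an action of $E$ such that $H^1(A)\otimes_E\C\simeq W$.
\end{lemma}

\begin{proof}
Choose a simple $A_0$ with $W\subset H^1(A_0,\C)$. The center $Z$ of $D=\End_G(H^1(A_0))$ is totally real or CM, and it embeds in $\C$ through its action on $W$. Some cyclotomic extension of $Z$ splits $D$. If $E$ contains this extension, then $H^1(A_0)\otimes_ZE$ is a multiple of an absolutely irreducible representation over $E$, which is the required $H^1(A)$.
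\end{proof}

The next lemma is a form of Deligne's construction~\cite[2.3.10]{Del79}.

\begin{lemma}\label{lem:exist}
Every admissible representation $R$ has a model.
\end{lemma}

\begin{proof}
Choose $M=\MT(A_0)$ such that $R$ factors through $\Lie M^\der_\C$, and let $\widetilde M$ be the simply connected cover of $M^\der$. Let $U$ be an irreducible rational representation of $\widetilde M$ with $R\subset U_\C$. Since $\widetilde M_\R$ is an inner form of a compact group, complex conjugation takes each irreducible representation to its dual. The center $Z$ of $\End_{\widetilde M}(U)$ is therefore totally real or CM. Choose a CM field $E\supset Z$ and put $U'=U\otimes_ZE$.

For $\sigma\colon E\to\C$, the eigenspace $U'_\sigma$ is a multiple of a conjugate of $R$. If this conjugate has level one, the eigenvalues of $\nu$ on it are $-c_\sigma$ and $1-c_\sigma$ for some $c_\sigma\in\Q$, and $c_{\bar\sigma}=1-c_\sigma$. Otherwise $\nu$ acts by zero, and we choose $c_\sigma\in\{0,1\}$ subject to the same relation. The operator $\mu'=\nu+(c_\sigma)_\sigma$ has eigenvalues $0$ and $1$, and $\mu'+\bar\mu'=1$. It defines a Hodge structure of type $\{(1,0),(0,1)\}$ on $U'$.

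This Hodge structure factors through the rational subgroup $M'\subset\mathrm{GL}(U')$ generated by $\widetilde M$ and the torus $\{z\in E^\times\mid z\bar z\in\mathbb G_m\}$. Its Weil operator induces a Cartan involution on $M'_\R/\mathbb G_m$, so it is polarizable~\cite[\S1.1]{Del79}. Hence $U'=H^1(A)$ for an abelian variety $A$. The Hodge structure of $A_0\times A$ factors through the fiber product of $M$ and $M'$ over the adjoint group of $M'$, and so does $G$. Consequently $\g$ acts on $U'_\C$ through the given representation of $\widetilde M$, and $R$ occurs in $H^1(A,\C)$.
\end{proof}

\begin{lemma}\label{lem:twist}
\leavevmode
\begin{enumerate}
\item If $W$ and $W'$ are models of $R$, then $W\otimes\chi_1\simeq W'\otimes\chi_2$ for some CM types $\chi_1,\chi_2$. If all conjugates of $R$ have level one, then $W\simeq W'$.
\item Let $W_1,W_2$ be models of $R_1,R_2$, and assume that $R_1\otimes R_2$ is irreducible and admissible. Then $W_1\otimes W_2\simeq W_3\otimes\chi$ for a model $W_3$ and a CM type $\chi$.
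\end{enumerate}
\end{lemma}

\begin{proof}
Work over a large CM field $E$, and fix a function $n_0$ on $\Hom(E,\C)$ defining a CM type.

(1) The line $\Hom_\g(W,W')$ is a character $\chi$ of weight zero, and $W\otimes\chi\simeq W'$. Its function $n$ takes values in $\{-1,0,1\}$, and vanishes wherever the conjugate of $R$ has level one. This gives the second assertion. For the first, define $(n_1,n_2)$ to be $(1,0)$, $(0,1)$ or $(n_0,n_0)$ where $n$ is $1$, $-1$ or $0$, respectively. Then $n_1$ and $n_2$ define CM types, and $n=n_1-n_2$.

(2) On each conjugate of $W_1\otimes W_2$, the weights of $\mu$ lie in $\{0,1\}$ or in $\{1,2\}$. Put $n=0$ where the weight $0$ occurs, $n=1$ where the weight $2$ occurs, and $n=n_0$ elsewhere. Complex conjugation exchanges the first two cases, so $n$ defines a CM type $\chi$. Then $W_3=W_1\otimes W_2\otimes\chi^{-1}$ is a model.
\end{proof}

\subsection{Admissible representations of a simple factor}
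Let $\h$ be a simple factor of $\g$, and let $\Sigma(\h)$ be the set of its non-trivial admissible representations. Tensor factors of admissible representations are admissible, so $\Sigma(\h)$ is non-empty.

\begin{prop}\label{prop:class}
One of the following holds.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\h$ is $\mathfrak{sl}(V)$, $\mathfrak{sp}(V)$ or $\so(V)$, and $\Sigma(\h)=\{V,V^\vee\}$.
\item $\h=\mathfrak{sl}(V)$ with $\dim V\geq4$, and $\Sigma(\h)$ consists of all the non-trivial $\bigwedge^jV$. For each non-compact conjugate, $\nu$ has two eigenvalues on the conjugate of $V$, one of which is simple.
\item $\h=\so(V)$ with $\dim V\geq7$, and $\Sigma(\h)$ consists of the spin representation, or of the two half-spin representations. For each non-compact conjugate, $\nu$ has eigenvalues $(1,0,\dots,0,-1)$ on the conjugate of $V$.
\end{enumerate}
\end{prop}

\begin{proof}
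On a non-compact factor, $\nu$ is conjugate to a minuscule coweight $\omega_r^\vee$. The irreducible representations of level one were listed by Satake~\cite{Sat65}, see~\cite[Table 1.3.9]{Del79}:
\[\begin{array}{c|c|l}
\text{type}&r&\text{representations of level one}\\ \hline
A_n&1,\ n&\text{all fundamental representations}\\
A_n&1<r<n&\text{the standard representation and its dual}\\
B_n&1&\text{the spin representation}\\
C_n&n&\text{the standard representation}\\
D_n,\ n\geq5&1&\text{the two half-spin representations}\\
D_n,\ n\geq5&n-1,\ n&\text{the standard representation}\\
D_4&\text{an outer node}&\text{those of the two other outer nodes.}
\end{array}\]
There are none in exceptional types. The set $\Sigma(\h)$ is the intersection of these lists over the non-compact conjugates of $\h$, and it is non-empty. In type $D_4$ it has one or two elements, and after relabeling by triality we are in case (i) or (iii), respectively. The other types are immediate.
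\end{proof}

\subsection{Embedding in a K3 space}
Cases (ii) and (iii) can be treated together, as in Satake's description of exterior powers by means of spinors.

\begin{lemma}\label{lem:K3}
In cases \textnormal{(ii)} and \textnormal{(iii)}, there are a totally real field $F\subset\R$ and a K3 space $T$ over $F$, which is an orthogonal sum $T_0\oplus T_1$ of $F$-linear Hodge structures, with the following properties. The Lie algebra $\g$ acts trivially on $T_1\otimes_F\C$. It acts on $T_0\otimes_F\C$ through $\h$, as $V\oplus V^\vee$ in case \textnormal{(ii)} and as $V$ in case \textnormal{(iii)}.
\end{lemma}

\begin{proof}
We first construct $T_0$ of weight zero such that each $(T_0)_\sigma$ has only the types $(1,-1)$, $(0,0)$, $(-1,1)$, with $h^{1,-1}\leq1$.

In case (ii), choose a model $W$ of $V$ and a field $E$ as in Lemma~\ref{lem:field}. On each conjugate of $W$, exactly one weight of $\mu$ has multiplicity at least $\dim V-1$. These weights define a CM type $\chi$. On each conjugate of $W\otimes\chi^{-1}$, all weights of $\mu$ vanish except possibly for a simple weight $\pm1$. Let $T_0$ be the $E$-form of $W\otimes\chi^{-1}$, viewed over the maximal totally real subfield $F$ of $E$.

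In case (iii), choose models $W_+,W_-$ of the two half-spin representations, or $W_+=W_-$ a model of the spin representation. Clifford multiplication embeds $V$ with multiplicity one in $\Hom(W_+,W_-)$, so $V$ extends to a representation of $G_\C$ of weight zero. On each conjugate, the derivative of $\mu$ differs from $\nu$ by an integer. After twisting by a character, we may assume that all these integers vanish. Let $T'$ be the irreducible rational Hodge structure containing $V$, let $D=\End_G(T')$, and let $Z$ be the center of $D$. The image of $G$ in $\mathrm{GL}(T')$ is now semisimple. The real forms which act on $T'_\R$ are $\so(d-2,2)$ and $\so(d)$, with $d=\dim V$, and their vector representations are real. Thus $D\otimes\R$ is a product of real matrix algebras. It follows that $Z$ is totally real, and that $D$ is split by any totally real extension $F$ of $Z$ with sufficiently divisible local degrees at the ramified primes of $D$. Let $T_0$ be an irreducible constituent of $T'\otimes_ZF$.

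In both cases, choose a CM quadratic extension $E'$ of $F$. Give $E'$ a Hodge structure of weight zero, with $n=\pm1$ above the places where $h^{1,-1}((T_0)_\sigma)=0$, and $n=0$ above the others. Take $T_1=E'$, or $T_1=E'\oplus F$ with $F$ of type $(0,0)$, so that $T_0\oplus T_1$ has odd dimension. An orthogonal sum of polarizations makes it a K3 space.
\end{proof}

\section{Generators for Hodge classes: proof of Theorem~\ref{thm:gen}}\label{sec:proofgen}

Fix an abelian variety $A$. Let $\CC$ be the smallest system containing the series (W) and (S) and, if $A$ has a compact factor, the series (T). Let $\Pi$ be the group of Lemma~\ref{lem:Pi}, and let $g\in\Pi(\C)$. We have to show that $g$ fixes the Hodge classes on $A$. We are free to multiply $g$ by an element of $G(\C)$.

Because $\CC$ contains the divisor classes, $g$ commutes with every $G$-linear map between two spaces of the form $H^1(B,\C)$. Hence $g$ acts on each model, independently of its embedding in such a space.

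\subsection{Normalization on CM abelian varieties}
By Andr\'e's theorem~\cite{And92}, every Hodge class on a CM abelian variety is a sum of pull-backs of split Weil classes, so it belongs to $\CC$. Thus $g$ acts on the cohomology of CM abelian varieties as a point of $G/G^\der$. The faithfully flat homomorphism $G\to G/G^\der$ is surjective on complex points. We may therefore assume that
\begin{equation}\label{eq:CM}
g\text{ acts trivially on all CM abelian varieties and on }\Q(1).
\end{equation}
In particular, $g$ preserves all polarizations. It also fixes the $\g$-invariant vectors in any $H^1(B,\C)$, since they come from the largest CM factor of $B$.

\subsection{Independence of the model}
Call a simple factor of $\g$ \emph{relevant} if it acts non-trivially on $H^1(A,\C)$. In the rest of the proof, the letter $R$ denotes an admissible representation of the product of the relevant factors.

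\begin{lemma}\label{lem:gR}
The element $g$ commutes with all $\g$-linear maps between models of $R$, and so defines an automorphism $g_R$ of $R$. If $R=R_1\otimes R_2$, where $R_1$ and $R_2$ involve disjoint sets of factors, then $g_R=g_{R_1}\otimes g_{R_2}$.
\end{lemma}

\begin{proof}
Suppose first that $A$ has no compact factor. Each conjugate of a non-trivial representation of a relevant factor then has positive level. So a non-trivial $R$ involves just one factor, and its models are all isomorphic by Lemma~\ref{lem:twist}(1). For trivial $R$ we use~\eqref{eq:CM}. This proves the lemma in this case.

Otherwise $\CC$ contains the tensor classes. Consider an isomorphism $\varphi\colon W_1\otimes W_2\to W_3\otimes\chi$ of representations of $G_\C$, where the $W_i$ are models and $\chi$ is a CM type. By Lemma~\ref{lem:field}, we can write these four representations as $H^1(A_i)\otimes_E\C$ with a common field $E$. Representations over $E$ which become isomorphic over $\C$ are isomorphic over $E$. Since $W_3\otimes\chi$ is irreducible, $\varphi$ is a multiple of a component of a tensor class. Hence $g$ commutes with $\varphi$. Both assertions now follow from Lemma~\ref{lem:twist} and~\eqref{eq:CM}.
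\end{proof}

\subsection{Determinants}
The passage to split Weil type by adding factors is a familiar device, compare~\cite{Del82,And92,Sch98}.

\begin{lemma}\label{lem:det}
We have $\det g_R=1$.
\end{lemma}

\begin{proof}
Write a model of $R$ as $W=H^1(B)\otimes_E\C$. Put $N=\dim W$, and let $p_\sigma$ be the dimension of the $\sigma$-eigenspace of $H^{1,0}(B)$. Since $p_\sigma+p_{\bar\sigma}=N$, there are CM types $n_1,\dots,n_N$ of $E$ with $\sum_jn_j(\sigma)=N-p_\sigma$ for all $\sigma$. Let $B_1,\dots,B_N$ be the corresponding abelian varieties, and put $B'=B\times B_1\times\dots\times B_N$.

The Hermitian form of a product polarization on $B'$ has signature $(N,N)$ at every place. So $(-1)^N$ times its discriminant is totally positive. Rescaling the polarization of $B_1$ by a totally positive element, we make the discriminant equal to $(-1)^N$. Then $B'$ is of split Weil type. The complex span of its Weil classes contains the line
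\[\det W\otimes\bigotimes_{j=1}^N\bigl(H^1(B_j)\otimes_E\C\bigr).\]
The element $g$ fixes this line pointwise, and the lemma follows from~\eqref{eq:CM}.
\end{proof}

\subsection{The action on one simple factor}

\begin{prop}\label{prop:factor}
Let $\h$ be a relevant factor, and let $H$ be the simply connected complex group with Lie algebra $\h$. There is $h\in H$ which acts as $g_R$ on every $R\in\Sigma(\h)$.
\end{prop}

\begin{proof}
Consider first case (i) of Proposition~\ref{prop:class}. If $W$ is a model of $V$, a polarization identifies $W^\vee(-1)$ with a model of $V^\vee$. Thus $g_{V^\vee}$ is the contragredient of $g_V$. If $V$ has an invariant bilinear form, Lemma~\ref{lem:gR}, applied to the isomorphism $V\to V^\vee$, shows that $g_V$ preserves it. By Lemma~\ref{lem:det}, $g_V$ lies in $\mathrm{SL}(V)$, $\mathrm{Sp}(V)$ or $\mathrm{SO}(V)$, respectively. Any lift to $H$ will do.

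In cases (ii) and (iii), take $T=T_0\oplus T_1$ as in Lemma~\ref{lem:K3}. Write $L$, $L_0$, $L_1$ for the complexifications of $T$, $T_0$, $T_1$ along $F\subset\C$. Then $C(L)$ is a summand of $H^1(\KS(T),\C)$, and $\g$ acts on it by left multiplication through $\h\subset\so(L_0)$.

We claim that $g$ acts on $C(L)$ as left multiplication by an element $u\in\Spin(L)$. Right multiplications and the parity operator are $G$-linear, so $g$ commutes with them. It is therefore left multiplication by an invertible element $u\in C^+(L)$. Next, $g$ fixes the spin classes, and hence the Casimir tensor of $\so(L)$. The contractions of this tensor with linear forms on one of its two factors span $\so(L)$, so $u$ normalizes $\so(L)$. As $\dim L$ is odd, every automorphism of $\so(L)$ is inner, and $\so(L)$ generates the matrix algebra $C^+(L)$. It follows that $u=zu'$ with $z\in\C^\times$ and $u'\in\Spin(L)$. Finally, a polarization which is invariant under $\mathcal G^\der$ restricts to a non-degenerate form on $C(L)$, preserved by both $u$ and $u'$. Thus $z=\pm1$. Since $-1\in\Spin(L)$, the claim follows.

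By Lemma~\ref{lem:gR}, $u$ commutes with every $\g$-linear endomorphism of $C(L)$. Left multiplication by a vector of $L_1$ is such an endomorphism. So $u$ fixes $L_1$ pointwise, that is, $u\in\Spin(L_0)$. Note also that $C(L)$ is a free left $C(L_0)$-module.

In case (iii), we have $\Spin(L_0)=H$, and every element of $\Sigma(\h)$ occurs in $C(L)$. We take $h=u$.

In case (ii), the summands $V$ and $V^\vee$ of $L_0$ are isotropic, because $V$ is not self-dual. The element of $\so(L_0)$ which is $1$ on $V$ and $-1$ on $V^\vee$ commutes with $\h$, and hence with $u$. So $u$ lies in the double cover of $\mathrm{GL}(V)$ inside $\Spin(L_0)$. As a representation of this double cover, $C(L)$ is a sum of copies of
\[\bigoplus_{j=0}^{\dim V}\ {\textstyle\bigwedge^j}V\otimes(\det V)^{-1/2}.\]
The summand $j=0$ is $\g$-invariant, so $g$ acts trivially on it by~\eqref{eq:CM}. Thus $u$ lies in the kernel of $(\det)^{1/2}$, which is $\mathrm{SL}(V)=H$. Every element of $\Sigma(\h)$ occurs in the displayed sum, and we again take $h=u$.
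\end{proof}

\subsection{End of the proof}
Choose an element $h$ as in Proposition~\ref{prop:factor} for each of the finitely many relevant factors. Their product defines a point $\gamma$ of $\MT(A)^\der(\C)$. Each irreducible summand of $H^1(A,\C)$ is a model of a tensor product $R=\bigotimes_iR_i$, where $R_i\in\Sigma(\h_i)$ for distinct relevant factors $\h_i$. All partial products are admissible, so Lemma~\ref{lem:gR} gives $g_R=\bigotimes_ig_{R_i}$. Therefore $g=\gamma$ on $H^1(A,\C)$, and both act trivially on $\Q(1)$. It follows that $g$ fixes every Hodge class on $A$. By Lemma~\ref{lem:Pi}, these classes belong to $\CC(A)$. \qed

\section{$K$-theory classes on mixed Tate varieties}\label{sec:tate}

In this section and the next, $X$ is smooth and projective over the number field $k\subset\C$, and $Y\subset X$ is a closed subscheme whose motive $M(Y)$ is mixed Tate in Voevodsky's category $DM(k,\Q)$.

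Choose a cubical hyperresolution $Y_\bullet\to Y$~\cite{GNPP88}. This is a finite diagram of smooth projective varieties, built from abstract blow-up squares. For a presheaf of spectra $\mathcal F$, we write $\mathcal F(Y_\bullet)$ for the homotopy limit over the diagram. It agrees with $\mathcal F(Y)$ if $\mathcal F$ satisfies cdh descent. Let $\widetilde Y\to Y$ be the proper surjection given by the disjoint union of the initial terms. By~\cite[8.2.5]{Del74}, the kernel of $H^i(Y)\to H^i(\widetilde Y)$ is $W_{i-1}H^i(Y)$. A \emph{Hodge class} in $H^{2j}(Y)$ is a rational class lying in $F^j$. Since $W_{2j-1}\cap F^j\cap\overline{F^j}=0$, we have:
\begin{equation}\label{eq:unique}
\text{a Hodge class on $Y$ is determined by its pull-back to $\widetilde Y$.}
\end{equation}

\subsection{Motivic classes}
Let $\mathcal R$ be the Tannakian category of systems of Hodge realizations over $k$. An object consists of a $k$-vector space with Hodge and weight filtrations, and of compatible rational mixed Hodge structures at all complex embeddings of $k$. Huber's realization functor~\cite{Hub00} recovers the objects $H^i(Y)$ of $\mathcal R$ from $M(Y)$, and gives the cycle class map on smooth projective varieties.

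We use the following consequences of Borel's theorems on the $K$-theory of number fields. The triangulated category of mixed Tate motives over $k$ has a bounded $t$-structure, whose heart $\mathcal T$ consists of the successive extensions of the $\Q(j)$~\cite{Lev93}. For $M,M'$ in $\mathcal T$ and $i\geq2$, we have $\Hom(M,M'[i])=0$. Finally, the realization functor $\mathcal T\to\mathcal R$ is fully faithful~\cite[\S1.6 and Proposition 2.14]{DG05}.

\begin{prop}\label{prop:motivic}
For any $\tilde\alpha\in H^{2p}(X(\C),\Q)$, the restriction $\tilde\alpha|_Y$ is the realization of an element of $\Hom(M(Y),\Q(p)[2p])$. In particular, it is a Hodge class, and $\tilde\alpha|_{\widetilde Y}$ is algebraic.
\end{prop}

\begin{proof}
Let $I$ be the image of $H^{2p}(X)\to H^{2p}(Y)$ in $\mathcal R$. It is pure of weight $2p$, so it embeds in $\operatorname{Gr}^W_{2p}H^{2p}(Y)$. The latter is a sum of copies of $\Q(-p)$, and hence so is $I$. Thus $\tilde\alpha|_Y$ is the Betti component of a morphism $\Q\to H^{2p}(Y)(p)$ in $\mathcal R$.

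Put $M=M(Y)^\vee(p)[2p]$. By full faithfulness, this morphism comes from a morphism $\Q\to\mathcal H^0(M)$ in $\mathcal T$. The obstruction to lifting it to $\tau_{\leq0}M$ lies in $\Hom(\Q,(\tau_{\leq-1}M)[1])$. This group vanishes, because $(\tau_{\leq-1}M)[1]$ is a successive extension of objects $M'[i]$ with $M'\in\mathcal T$ and $i\geq2$. Composing a lift with $\tau_{\leq0}M\to M$ gives the required class.
\end{proof}

\subsection{The Chern character}
Let $HC^-$ denote negative cyclic homology over $\Q$. For a smooth $k$-variety $V$ we have $\Omega^1_{V/\Q}=\Omega^1_{V/k}$, and there is a natural decomposition
\[HC^-(V)\simeq\prod_{j}R\Gamma\bigl(V,\Omega^{\geq j}_{V/k}\bigr)[2j].\]
We normalize it so that the trace map $K\to HC^-$ induces the usual Chern character on vector bundles~\cite{Wei97}. By the degeneration of the Hodge spectral sequence~\cite{Del74,GNPP88},
\begin{equation}\label{eq:HC}
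\pi_0HC^-(X)=\bigoplus_jF^jH^{2j}_\dR(X/k),\qquad \pi_0HC^-(Y_\bullet)=\bigoplus_jF^jH^{2j}_\dR(Y/k).
\end{equation}
For $x\in\pi_0K(Y_\bullet)$, let $\ch_j(x)$ be the components of its trace.

\begin{lemma}\label{lem:rational}
Each $\ch_j(x)$ is a Hodge class on $Y$.
\end{lemma}

\begin{proof}
Only rationality has to be checked. By~\cite[\S4.3]{MV99}, the $K$-theory space of smooth varieties is represented in the motivic homotopy category by $\Z\times\mathrm{Gr}$, where $\mathrm{Gr}$ is the infinite Grassmannian. So $x$ is a morphism $\varphi$, in that category, from the homotopy colimit of $Y_\bullet$ to $\Z\times\mathrm{Gr}$. De Rham and Betti cohomology are $\mathbb A^1$-invariant Nisnevich sheaves, and their comparison is a morphism of sheaves. Hence $\varphi^*$ is defined on both, and preserves rational classes. By naturality, $\ch_j(x)$ is the image under $\varphi^*$ of the Chern character of the tautological class, which is rational.
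\end{proof}

\begin{prop}\label{prop:x}
For any $\tilde\alpha\in H^{2p}(X(\C),\Q)$, there are $m\geq1$ and $x\in\pi_0K(Y_\bullet)$ with $\ch_p(x)=m\,\tilde\alpha|_Y$ and $\ch_j(x)=0$ for $j\neq p$.
\end{prop}

\begin{proof}
On smooth varieties, the motivic Chern character is an equivalence of presheaves of spectra $K_\Q\simeq\bigoplus_j\Q(j)[2j]$~\cite{Rio10,CD19}. Taking the limit over $Y_\bullet$ gives
\[\pi_0K(Y_\bullet)\otimes\Q\simeq\bigoplus_j\Hom(M(Y),\Q(j)[2j]).\]
Choose $x$ corresponding to a multiple $my$ of the class $y$ of Proposition~\ref{prop:motivic}. The required equalities hold after pull-back to the smooth variety $\widetilde Y$. They hold on $Y$ by Lemma~\ref{lem:rational} and~\eqref{eq:unique}.
\end{proof}

\section{Existence of cycles to all orders: proof of Theorem~\ref{thm:formal}}\label{sec:proofformal}

\subsection{Motivated classes}
This step is a variant of Andr\'e's deformation argument. By Proposition~\ref{prop:motivic}, the image of $\tilde\alpha$ in $H^{2p}(\widetilde Y)$ is algebraic. Andr\'e's category of motives is semisimple~\cite[Th\'eor\`eme 0.4]{And96}, so there is a motivated class $\beta\in H^{2p}(X)$ with the same image. The restriction of $\tilde\alpha-\beta$ to $Y$ is a Hodge class by Proposition~\ref{prop:motivic}, and it vanishes by~\eqref{eq:unique}. Then $\tilde\alpha-\beta$ vanishes on a neighborhood of $Y(\C)$. This neighborhood contains a smooth fiber, so the class vanishes on all smooth fibers. Thus $\alpha=\beta|_{X_u}$ is motivated, which proves (1).

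\subsection{Lifting to the thickenings}
The homotopy fiber of $K\to HC^-$ satisfies cdh descent on schemes of finite type over $k$. In particular, it is invariant under nilpotent thickenings. This is~\cite[Theorem 4.6]{CHSW08}, which rests on theorems of Goodwillie and Corti\~nas. Consequently the square
\[\begin{CD}
\operatorname{holim}_nK(Y_n) @>>> \operatorname{holim}_nHC^-(Y_n)\\
@VVV @VVV\\
K(Y_\bullet) @>>> HC^-(Y_\bullet)
\end{CD}\]
is homotopy cartesian.

Take $m$ and $x$ as in Proposition~\ref{prop:x}. The class $\ch_p(x)\in F^pH^{2p}_\dR(Y/k)$ lies, over $\C$, in the image of $H^{2p}(X)$. By strictness of the Hodge filtration, it has a preimage in $F^pH^{2p}_\dR(X/k)\otimes_k\C$, and hence also in $F^pH^{2p}_\dR(X/k)$. By~\eqref{eq:HC}, this preimage is an element of $\pi_0HC^-(X)$ whose image in $\pi_0HC^-(Y_\bullet)$ is the trace of $x$. Restricting it to the $Y_n$, we see that the trace of $x$ lifts to the upper right corner of the square. Therefore $x$ lifts to $\pi_0\operatorname{holim}_nK(Y_n)$, and we obtain a compatible system $(\xi_n)$.

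The class $\xi_1$ is a difference of vector bundles on the projective scheme $Y$. The components of its topological Chern character are Hodge classes, as one sees by twisting and mapping to Grassmannians. On $\widetilde Y$, this Chern character equals $m\tilde\alpha$. By~\eqref{eq:unique}, we get $\ch(\xi_1)=m\,\tilde\alpha|_Y$. This proves (2).

\subsection{From vector bundles to flat subschemes}
Fix $n$, and let $\cO(1)$ be an ample line bundle on $\fX$ of class $\eta$. The morphism $\fX_n\to X$ factors through some $Y_{n'}$. Let $\xi\in K_0(\fX_n)$ be the pull-back of $(-1)^{p-1}\xi_{n'}$. Any vector bundle on $\fX_n$ is a quotient of some $\cO(-a)^{\oplus N}$, with locally free kernel. We can thus write
\[\xi=[\mathscr E]-N[\cO(-a)]\]
with $\mathscr E$ a vector bundle and $N\geq p$. The rank of $\mathscr E$ is $N$, since $\xi$ has rank zero. Choose $b$ such that $\mathscr E(b)$ is globally generated. On $\fX_1$, the Chern character of $\xi\cdot[\cO(b)]$ starts with the term $(-1)^{p-1}m\tilde\alpha$. Newton's formulas give
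\begin{equation}\label{eq:cp}
c_p(\mathscr E(b))=(p-1)!\,m\,\tilde\alpha+\binom Np(b-a)^p\,\eta^p .
\end{equation}

Take $N-p+1$ general sections of $\mathscr E(b)$ over $\fX_n$, and let $Z\subset\fX_n$ be the subscheme defined by their maximal minors. By global generation, $Z\cap\fX_1$ is empty or of pure codimension $p$. Since $\fX_1$ is Cohen--Macaulay, the Eagon--Northcott complex of these sections restricts to a resolution of $\cO_{Z\cap\fX_1}$. Its terms are flat over the Artinian ring $\C[t]/(t^n)$. It is therefore a resolution of $\cO_Z$, and $Z$ is flat by the local criterion. By~\cite[Theorem 14.4]{Ful98}, the class of $Z\cap\fX_1$ is $c_p(\mathscr E(b))\cap[\fX_1]$. Together with~\eqref{eq:cp}, this proves (3). \qed

\section{Proof of Corollary~\ref{cor:main}}\label{sec:proofcor}

It remains to place the first two series in totally degenerate families.

\begin{prop}\label{prop:td}
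Let $\alpha$ be a class of the series \textnormal{(W)} or \textnormal{(S)} on an abelian variety $B$. There is a totally degenerate morphism $f\colon X\to S$, which is an abelian scheme over a dense open subset of $S$, such that $B$ is isogenous to a fiber of this abelian scheme and $\alpha$ is monodromy invariant.
\end{prop}

\begin{proof}
Consider the Shimura datum of Hodge type given by the unitary similitude group in case (W), and by the group $\mathcal G$ of Section~\ref{sec:series} in case (S). At neat level, the component through $B$ carries an abelian scheme with fiber $B$. Its monodromy lies in the derived group, which fixes $\alpha$.

There is a rational boundary component whose weight filtration on $H^1$ has $\operatorname{Gr}^W_1=0$. In case (W), it is given by a maximal isotropic subspace of the Hermitian form. In case (S), the space $T$ has dimension at least five and is indefinite at every real place. It contains an isotropic vector $e$ by the Hasse--Minkowski theorem. The monodromy logarithms in the open cone of the corresponding boundary component are left multiplications by elements $ev$, with $v\in e^\perp$ anisotropic at every place. On $C(T)$, such an operator has kernel and image both equal to $eC(T)$, as required.

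By Pink's theory~\cite[Chapters 6, 7, 9 and 12]{Pin90}, the abelian scheme and its base admit compatible smooth projective toroidal compactifications $X\to S$ over a number field; see also~\cite{Lan12} for the PEL case. The preimage of a stratum of $S$ is a union of strata of $X$. Above our boundary component the abelian parts are trivial, so all strata are unions of tori, which are split after a finite extension of the field. Take for $s$ a zero-dimensional stratum of $S$ above this component. Then $f^{-1}(s)$ is stratified by split tori, and its motive is mixed Tate by the localization triangle.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Divisor classes are algebraic, and the operations of Theorem~\ref{thm:gen} preserve algebraic classes. Since the series (S) and (T) have codimension two, this gives (1).

In the situation of (2), Theorem~\ref{thm:gen} shows that some class of the series (W) or (S) is not algebraic. Place it in a family as in Proposition~\ref{prop:td}. By the properness of relative Hilbert schemes, an invariant class which is algebraic on a very general fiber is algebraic on every smooth fiber. So our class is not algebraic on the very general fiber.
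\end{proof}

\end{document}
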